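# Infinitely many local minimizers of conformally invariant curvature energies in even dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Möbius invariant, coercive curvature energies of closed immersed manifolds of even dimension $n=2h\ge4$, with principal term $\int|\nabla^{h-1}A|^2$. We prove that every regular homotopy class of immersions of a simply connected manifold contains infinitely many real-analytic local minimizers, with energies tending to infinity. This includes the class of the round sphere. The barrier around these minimizers exceeds every finite tower of exponentials of their energy, and every computable function of it when $n\ge6$. The proof combines a weighted gradient flow, a connected sum inequality, and a bound on the filling area of loops along paths of bounded energy.

## 1. Introduction

### 1.1. Analytical and variational setting

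A scale-invariant curvature energy poses a local problem and a global one. The local problem is the regularity of weak critical points. It was solved by Rivière [21] for the Willmore energy, by Bernard, Lan, Martino and Rivière [3] in dimension four, and by Lan [11] in all even dimensions. The global problem is to find the critical points, and to decide whether lowering the energy brings an immersion into a standard shape. This article concerns the global problem.

Let $n=2h\ge4$, and let $\Phi$ be an immersion of a closed $n$-manifold $\Sigma$ into a Euclidean space. Write $A$ for its second fundamental form, $\nabla$ for the normal covariant derivative and $\mu$ for the induced measure. The energies studied in [11] are
$$
E(\Phi)=\int_\Sigma\Big(|\nabla^{h-1}A|^2+\sum_\lambda c_\lambda P_\lambda\Big)\,d\mu. \tag{1.1}
$$
Here each $P_\lambda$ is a complete contraction of $\nabla^{k_1}A\otimes\dots\otimes\nabla^{k_{2s}}A$ with $s\ge2$, $k_i\le h-1$ and $\sum(k_i+1)=n$. The natural norm, introduced by Martino and Rivière [17], is
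$$
\mathcal E(\Phi)=\int_\Sigma\mathfrak e\,d\mu,\qquad \mathfrak e=\sum_{l=0}^{h-1}|\nabla^lA|^{\frac n{l+1}}.
$$

**Definition 1.1.** Fix $m>n$. An energy (1.1) is *admissible* if the following hold for all closed immersions $\Phi$ into $\mathbb R^{m+1}$.

- **(M)** $E(T\circ\Phi)=E(\Phi)$ for every Möbius map $T$ whose pole is off the image.
- **(C)** $E(\Phi)\ge\kappa\,\mathcal E(\Phi)$, for a fixed $\kappa>0$.

We work with immersions into $S^m\subset\mathbb R^{m+1}$, and identify $S^m$ with $\mathbb R^m\cup\{\infty\}$. By (M), the energy may be computed in any stereographic projection that is defined on the image.

Admissible energies exist for all even $n\ge4$ and all $m>n$ (Lemma 2.2). For $n=4$ they include, up to the factor $16$,
$$
\int_\Sigma\Big(|\nabla H|^2-|H\cdot A|^2+7|H|^4+\beta|\mathring A|^4\Big)d\mu,\qquad\beta>\tfrac1{12}. \tag{1.2}
$$
Here $H$ is the mean curvature vector and $\mathring A$ is the trace-free part of $A$. The first three terms form the Graham–Reichert energy [7].

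### 1.2. The main result

Let $F:[0,\infty)\to[0,\infty)$ be increasing, with $F(t)>t$. If $n=4$, assume that $F$ is bounded by a finite iterate of $\exp$. If $n\ge6$, assume only that $F$ is bounded on the integers by a computable function.

**Theorem 1.2.** *Let $n\ge4$ be even, $m>n$, and let $E$ be admissible. Let $\Sigma$ be a closed simply connected $n$-manifold and $\mathcal R$ a regular homotopy class of immersions $\Sigma\to S^m$. Then there are $\Psi_j\in\mathcal R$ such that:*

1. *$E(\Psi_j)\to\infty$;*
2. *every path of immersions from $\Psi_j$ to an immersion of smaller energy reaches the level $F(E(\Psi_j))$;*
3. *each $\Psi_j$ is a local minimizer of $E$, and is real-analytic in harmonic coordinates.*

Thus every class contains infinitely many stable critical points that are pairwise inequivalent under Möbius maps and reparametrizations. For the sphere we also obtain the following.

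**Corollary 1.3.** *There are smoothly unknotted hyperspheres $S\subset\mathbb R^{n+1}\subset S^m$ such that every regular homotopy from $S$ to a round sphere reaches the level $F(E(S))$. In particular, no energy-decreasing flow deforms all unknotted hyperspheres into round ones.*

We do not claim that the $\Psi_j$ are embedded. Some lower bound such as (C) is needed for our argument, and the Graham–Reichert energy itself is unbounded below [7, 16].

### 1.3. Geometric background

Theorem 1.2 is false in dimension two. Bryant [6] classified the Willmore spheres in $S^3$, and the index formula of Hirsch and Mäder-Baumdicker [9] shows that all non-round ones are unstable. So the round sphere is the only local minimizer. Minimizers of each genus were constructed by Simon [22] and Bauer–Kuwert [2], the latter through a strict inequality for connected sums.

In higher dimensions, Martino and Rivière [17] proved a weak compactness theorem under a bound on $\mathcal E$. Wu and Yan [24] proved the analogue of the Bauer–Kuwert inequality for $n=4$. We know of no earlier result that produces infinitely many local minimizers for an energy of the form (1.1).

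The idea that the complexity of the trivial group forces deep local minima is due to Nabutovsky [19]. He applied it to hyperspheres of dimension at least five and to a functional defined by the thickness of a tubular neighborhood. It was developed for Riemannian metrics by Nabutovsky–Weinberger [20], and in dimension four by Lishak–Nabutovsky [14]. Those functionals control the geometry pointwise, and the minimizers obtained have limited regularity. Here the functional is a critical integral, and the minimizers solve its Euler–Lagrange equation.

### 1.4. Strategy of the proof and new challenges

Nabutovsky's method needs two things. Each component of a sublevel set must contain a minimizer. Also, a sublevel set must contain an explicitly bounded number of geometric types. For $E$, the sublevel sets are not compact, even modulo the Möbius group, because bubbles and arbitrarily long necks can form. This obstructs both steps.

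Our basic tool is a gradient flow whose speed is weighted by the local scale of curvature concentration. In unit time it smooths all bubbles and necks at once, without increasing the energy. The estimates follow the localized method of Kuwert–Schätzle [10].

For the first step, we cut a concentrating sequence along a neck, treat the two pieces by induction, and glue them back with a gain of energy as in [2, 24]. All these operations are realized by paths of almost no energy cost, so they preserve the component.

For the second step, we change the induced metric conformally so that every long neck is pinched. The cross-sections $S^{n-1}$ are simply connected, so short loops remain easy to fill. This bounds the change of the filling area along any path below the level $\Lambda$ by a factor $\exp\exp(\Lambda^C)$.

Section 2 contains preliminary estimates, and Section 3 constructs the flow. Sections 4 and 5 carry out the two steps. Section 6 proves the main theorem.

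## 2. Preliminaries

### 2.1. Notation

- Constants $c,C$ depend only on $n,m,E$, unless stated otherwise. We write $a\asymp b$ if $ca\le b\le Ca$. The ambient dimension $d$ is $m$ or $m+1$.
- We write $g$ for the induced metric, $y=\Phi(p)$ for the position, and $y^\perp$ for its normal part. Set $\nu=\mathfrak e\,\mu$. For $B\subset\mathbb R^d$, $\mu(B)$ and $\nu(B)$ are the measures of $\Phi^{-1}(B)$.
- The monomial $|\nabla^{i_1}A|\cdots|\nabla^{i_r}A|$ has *degree* $r$ and *weight* $\sum(i_l+1)$.
- An immersion into $\mathbb R^d$ is *one-ended* if, outside a compact part of its connected domain, it parametrizes the exterior of a ball in an $n$-plane.
- We set $\tilde E=E-E(S^n)$, where $S^n=\mathbb R^n\cup\{\infty\}$ is the round sphere. "Möb" is the identity component of the Möbius group of $S^m$.

We use the compactness theorem of Langer and Breuning [12, 4]. Proper immersions with locally uniform bounds on the area and on all $\nabla^lA$ subconverge locally smoothly after reparametrization.

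### 2.2. Area growth

The next lemma combines Simon's monotonicity formula [22] with a Hardy inequality; compare [17].

**Lemma 2.1.** *Let $\Phi$ be closed ($\theta=0$) or one-ended ($\theta=1$). For every choice of origin and every $r>0$,*
$$
\frac34\Big(\frac{\mu(B_r)}{r^n}+\int_{|y|>r}\frac{|y^\perp|^2}{|y|^{n+2}}\,d\mu\Big)\le\theta|B^n|+C\mathcal E(\Phi). \tag{2.1}
$$
*In particular, $\mathcal E(\Phi)\ge c$ if $\Phi$ is closed, or if it is one-ended and has a double point.*

*Proof.* Apply the divergence theorem to $y/\max(|y|,r)^n$. The expression in parentheses then equals
$$\theta|B^n|-\int\frac{H\cdot y}{\max(|y|,r)^n}\,d\mu.$$
Young's inequality gives (2.1) with $\int|H|^2|y|^{2-n}$ in place of $C\mathcal E$.

For $1\le j<h$ we have $\operatorname{div}_\Sigma(|y|^{2j-n}y)\ge2j|y|^{2j-n}$. Hence every compactly supported Lipschitz function $f$ satisfies
$$
\int f^2|y|^{2j-n}\le C\int\big(|\nabla f|^2+f^2|H|^2\big)|y|^{2j+2-n}.
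$$
Apply this to the monomials of weight $j$, for $j=1,\dots,h-1$ in turn. The square of a monomial of weight $h$ is at most $C\mathfrak e$, so $\int|H|^2|y|^{2-n}\le C\mathcal E$.

For the last assertion, let $r\to0$ at a point of the image, respectively at the double point. ∎

Thus a closed immersion with $E\le\Lambda$ satisfies $\mu(B_r)\le C\Lambda r^n$ for all balls.

### 2.3. Admissible energies

After normalization, the Graham–Reichert energy of dimension $n$ has the form (1.1) and satisfies (M) in every codimension; see [7] and [11, §1.3]. The Chern–Gauss–Bonnet integral and $\int|\mathring A|^n$ are Möbius invariant combinations of the $P_\lambda$. By adding a multiple of the former, we can make the energy of the round sphere positive.

**Lemma 2.2.** *If $E_0$ has the form (1.1), satisfies (M), and has $E_0(S^n)>0$, then $E_0+\beta\int|\mathring A|^n$ is admissible for large $\beta$.*

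*Proof.* The Codazzi equation gives $|\nabla^jA|\le C|\nabla^j\mathring A|$ for $j\ge1$. Hamilton's interpolation inequality [8, §12] gives, for $0\le j\le h-2$ and $\delta>0$,
$$
\int|\nabla^j\mathring A|^{\frac n{j+1}}\le\delta\int|\nabla^{h-1}A|^2+C_\delta\int|\mathring A|^n.
$$
Expand the $P_\lambda$ using $A=\mathring A+gH$. The coefficient of $|H|^n$ is positive, because $E_0(S^n)>0$.

Every other term contains a factor $\mathring A$, or a factor $\nabla^jA$ with $1\le j\le h-2$, or else consists of one factor $\nabla^{h-1}A$ and $h$ factors $H$. The last type is excluded by parity if $h=2$. If $h\ge3$, one integration by parts reduces it to the preceding types. By Young's inequality, all these terms are bounded by $\delta\mathcal E+C_\delta\int|\mathring A|^n$. This gives (C). ∎

For (1.2), the integrand equals $|\nabla H|^2+3|H|^4-|H\cdot\mathring A|^2+\beta|\mathring A|^4$. When $\beta>1/12$ it controls $|\nabla H|^2+|A|^4$. Moreover $\int|\nabla A|^2\le16\int|\nabla H|^2+C\int|A|^4$, so (C) holds.

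## 3. Smoothing at the scale of concentration

### 3.1. A localized interpolation inequality

Let $J\ge3$ and $q=2J+2$. Let $\gamma$ be a cutoff function with $0\le\gamma\le1$ and $|\nabla\gamma|\le C$, and put $f_i=\gamma^{i+1}|\nabla^iA|$.

**Lemma 3.1.** *For each $\delta>0$ there is $\varepsilon_1=\varepsilon_1(\delta,J)>0$ with the following property. Suppose $\|A\|_{L^n(\{\gamma>0\})}\le\varepsilon_1$. Let $\Pi=f_{i_1}\cdots f_{i_r}$ have degree $r\ge2$, weight at most $q$, and all $i_l\le J$. If $\Pi$ is not $f_J^2$, then*
$$
\int\Pi\le\delta\int f_J^2+C_{\delta,J}\int f_0^2 .
$$

*Proof.* If one factor carries at least half of the weight, separate it from the rest by Cauchy's inequality. Young's inequality, applied to the square of the rest or otherwise to $\Pi$ itself, produces powers $f_i^p$ with $i<J$ and $2\le p\le q/(i+1)$. Hence
$$
\Pi\le\delta f_J^2+C_\delta\sum_{i<J}\big(f_i^2+f_i^{q/(i+1)}\big).
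$$
Put $I_i=\int f_i^{q/(i+1)}$. For $1\le i<J$ and $p\ge2$, integration by parts gives
$$
\int f_i^p\le C\int f_{i-1}f_i^{p-2}f_{i+1}+C\int f_{i-1}f_i^{p-1}.
$$
Taking $p=2$ and $p=q/(i+1)$, we get, for every $\delta>0$,
$$
\int f_i^2\le\delta\!\int f_{i+1}^2+C_\delta\!\int f_{i-1}^2,\qquad I_i\le\delta I_{i+1}+C_\delta\Big(I_{i-1}+\!\int f_{i-1}^2\Big). \tag{3.1}
$$
By induction on $i$,
$$\sum_{i<J}\Big(I_i+\int f_i^2\Big)\le\delta I_J+C_\delta\Big(I_0+\int f_0^2\Big).$$

It remains to estimate $I_0$. Apply the Michael–Simon inequality [18] to $f_0^a$, where $a=q(n-1)/n$:
$$
I_0^{\frac{n-1}n}\le C\int|A|\,\big(f_0^{a-2}f_1+f_0^{a-1}+f_0^a\big).
$$
Hölder's and Young's inequalities give $I_0\le C\varepsilon_1^{n/(n-1)}\big(I_0+I_1+\int f_0^2\big)$. For small $\varepsilon_1$, the terms $I_0$ and $I_1$ are absorbed. ∎

### 3.2. The weighted gradient flow

Let $\eta>0$ be a small constant, whose value is fixed in Section 5.2. For $\Lambda\ge1$ put $\varepsilon=(\eta/\Lambda)^n$, and set $k_0=2n+2$. A *scale function* for $\Phi$ is a $1$-Lipschitz function $\rho:\mathbb R^d\to(0,\infty)$ such that
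$$
\nu\big(B_{\rho(y)/8}(y)\big)\le\varepsilon\qquad\text{for all }y\in\mathbb R^d.
$$

**Proposition 3.2.** *Let $\Phi$ be a closed immersion into $\mathbb R^d$ with $E(\Phi)\le\Lambda$, and let $\rho$ be a scale function for it. There is a path $(\Phi_t)_{0\le t\le1}$ starting at $\Phi$, depending continuously on $(\Phi,\rho)$, along which $E$ does not increase, and such that:*

1. *$|\Phi_t-\Phi|\le C\eta\,\rho(\Phi)$.*
2. *At $t=1$, $|A|\le C\eta/\rho$ and $|\nabla^lA|\le C_l\rho^{-l-1}$ for all $l$.*
3. *If $|\nabla^lA|\le(\eta/\Lambda)\rho^{-l-1}$ for $l\le k_0$ at $t=0$, then $|A|\le C\eta/\rho$ for all $t$.*

*The constants do not depend on $\eta$ or $\Lambda$.*

*Proof.* Fix a nonnegative bump function $\chi$, supported in $B_{1/2}$ and positive at $0$. Set
$$
\phi(y)=\int\chi\Big(\frac{y-z}{\rho(z)}\Big)\rho(z)^{n+2-d}\,dz .
$$
Then
$$\phi\asymp\rho^{n+2},\qquad |D^l\phi|\le C_l\rho^{n+2-l}. \tag{3.2}$$
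The $L^2$ gradient of $E$ is $\mathcal W=2n(-1)^{h+1}\Delta^hH+\cdots$, where $\Delta=\nabla^i\nabla_i$. The omitted terms are contractions of weight $n+1$ and degree at least three. Consider the flow
$$
\partial_t\Phi=-\phi(\Phi)\,\mathcal W.
$$
For normal graphs this is a quasilinear parabolic system with scalar principal part. By the standard theory (see for instance [15]), it has a unique short-time solution, which depends continuously on the data. The energy is non-increasing. The estimates below use only (3.2).

*Step 1: the differential inequality.* Let $B(y)\subset B'(y)\subset B''(y)$ be the balls about $y$ of radii $\rho(y)/100$, $\rho(y)/50$ and $\rho(y)/25$. Fix $y$, and rescale so that $\rho(y)=1$. Let $\gamma$ be the pullback of an ambient cutoff that equals $1$ on $B(y)$ and is supported in $B'(y)$. Let $k\le k_0$, $J=k+h+1$ and $q=2J+2$.

For the normal velocity $V=-\phi\mathcal W$, we have
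$$\partial_t\nabla^kA=\nabla^{k+2}V+\sum_{a+b+c=k}\nabla^aA*\nabla^bA*\nabla^cV.$$
By Simons' identity, the leading term is $-2\phi(-\Delta)^{h+1}\nabla^kA$. Differentiate $\int\gamma^q|\nabla^kA|^2$ in time, and integrate by parts until no factor has more than $J$ derivatives. This is possible because all terms have weight at most $q$.

The leading term gives $-4\int\phi\gamma^q|\nabla^JA|^2$. Every other term has degree at least two, and degree at least four if its weight is $q$. Each ambient derivative falling on $\phi$ or on the cutoff lowers the weight by one and costs at most one power of $\gamma$. So all the other terms are bounded by products as in Lemma 3.1. As long as $\sup_y\|A\|_{L^n(B'(y))}\le\varepsilon_1$, we obtain
$$
\frac d{dt}\int\gamma^q|\nabla^kA|^2+c\int\gamma^q|\nabla^{k+h+1}A|^2\le C\int_{B'(y)}|A|^2,\qquad k\le k_0. \tag{3.3}
$$

*Step 2: smallness persists.* Set
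$$
Y(t)=\sup_y\int_{B(y)}\big(\rho(y)^{2-n}|A|^2+|\nabla^{h-1}A|^2\big).
$$
Hölder's inequality and Lemma 2.1 give $Y(0)\le C\eta^2$. Each $B''(y)$ is covered by a bounded number of balls $B(y')$. So (3.3), with $k=0$ and $k=h-1$, and Gronwall's lemma give $Y(t)\le C\eta^2$ for $t\le1$, as long as the $L^n$ bound holds.

Under that bound, the mean curvature term in the Michael–Simon inequality can be absorbed. By Kato's inequality, the Euclidean Sobolev embeddings then hold for tensors on these balls. Together with the first inequality in (3.1), they give
$$\|A\|_{L^n(B''(y))}\le CY^{1/2}\le C\eta.$$
For small $\eta$ this is less than $\varepsilon_1/2$. So the $L^n$ bound persists while the flow exists and $t\le1$.

*Step 3: higher derivatives.* Multiply (3.3) by cutoffs in time and argue by induction on $k$, using the dissipation term and (3.1). For $k\le k_0$ and $t\in[1/2,1]$ this gives
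$$\rho(y)^{2k+2-n}\int_{B(y)}|\nabla^kA|^2\le C\eta^2.$$
By the Sobolev embedding, $|\nabla^lA|\le C\eta\rho^{-l-1}$ for $l\le n+1$. Interior Schauder estimates for local graphs bound all higher derivatives. Under the hypothesis of (3), no time cutoff is needed, and (3) follows.

For $\theta\le1$, the pair $(\theta\rho,\theta^{n+2}\phi)$ satisfies the same hypotheses as $(\rho,\phi)$. Taking $\theta^{n+2}=t$, we obtain the above estimates at time $t$, with $\rho$ replaced by $t^{1/(n+2)}\rho$. In particular,
$$|\partial_t\Phi|\le C\eta\,t^{-\frac{n+1}{n+2}}\rho(\Phi),$$
which gives (1). These bounds also exclude a singularity at any time $t\le1$. ∎

A *configuration* is a finite list $Z$ of pairs $(z_i,s_i)\in\mathbb R^d\times(0,\infty)$. Put
$$
\rho_Z(y)=\min_i\big(s_i+|y-z_i|\big).
$$

**Lemma 3.3.** *If $E(\Phi)\le\Lambda$, there is a configuration $Z$ with at most $C\Lambda/\varepsilon$ entries such that $\rho_Z$ is a scale function for all immersions near $\Phi$. This remains true if entries are added to $Z$.*

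*Proof.* Choose disjoint closed balls $\bar B_{s_i}(z_i)$ of $\nu$-mass at least $\varepsilon/2$, one after another. At each step, take the radius to be at most twice the infimum of those available. By (C), the process stops after at most $C\Lambda/\varepsilon$ steps.

A closed ball $\bar B_r(y)$ of mass at least $\varepsilon/2$ meets a chosen ball with $s_i\le2r$. Hence $\rho_Z(y)\le5r$. This proves the first assertion, with room for perturbation. Adding entries only decreases $\rho_Z$. ∎

## 4. Connected sums and minimization in sublevel sets

In this section all closed manifolds are oriented and simply connected. We write $\Phi\sim_L\Phi'$ if $\Phi$ is joined to an orientation-preserving reparametrization of $\Phi'$ by a path of immersions into $S^m$ along which $\tilde E<L$.

### 4.1. Cutting and gluing

We use the following locality principle. Suppose two finite families of closed immersions into $S^m$ consist of the same pieces, apart from compact parts lying in $\mathbb R^m$. Then their total energies differ by the difference of the Euclidean integrals (1.1) over those parts. To see this, perturb the common pieces off $\infty$ and use continuity.

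A *flat neck* of $\Phi$ is an open subset of $\Sigma$ on which $\Phi$ parametrizes an annulus centered at $0$ in an $n$-plane $P$ through $0$. Its core sphere separates $\Sigma$. Cut along this sphere, and cap the two sides with the two discs into which its image divides $P\cup\{\infty\}$. This gives closed immersions $\Phi^+$ and $\Phi^-$. Their domains are simply connected by van Kampen's theorem. Locality, applied to $\{\Phi,P\cup\{\infty\}\}$ and $\{\Phi^+,\Phi^-\}$, gives
$$
\tilde E(\Phi)=\tilde E(\Phi^+)+\tilde E(\Phi^-). \tag{4.1}
$$

**Lemma 4.1.** *If $\Psi$ is one-ended and $\bar\Psi$ is its closure in $S^m$, then $\tilde E(\bar\Psi)\ge\kappa\,\mathcal E(\Psi)$. Every closed immersion has $\tilde E\ge0$, and $\tilde E\ge c$ if it has a double point.*

*Proof.* By locality, $\tilde E(\bar\Psi)$ is the Euclidean integral (1.1) over $\Psi$. Insert $k$ small copies of $\Psi$ into a flat disc of a fixed closed immersion $\Phi_*$. Then (C) gives
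$$E(\Phi_*)+k\tilde E(\bar\Psi)\ge\kappa k\,\mathcal E(\Psi).$$
Let $k\to\infty$.

A closed immersion can be flattened in a ball of radius $r$ about a point, at an energy cost $O(r^2)$, by cutting off its graph function. Choose this point away from the given double point, if there is one, and perturb the other sheets off it. Sending it to $\infty$ gives a one-ended immersion. Now apply the first assertion and Lemma 2.1. ∎

A *marking at $0$* of $\Phi$ is a pair $(p,T)\in\Sigma\times\text{Möb}$ such that $T\Phi(p)=0$ and $T\Phi$ is tangent there to $S^n$, with orientation. Markings at $\infty$ are defined in the same way. The markings of either kind form a connected space.

Let $\Phi^1$ be marked at $0$ and $\Phi^2$ at $\infty$, and apply the marking maps. Near the marked points, the two immersions are graphs over $\mathbb R^n$ of functions
$$
u_1=Q_1(x)+O(|x|^3),\qquad u_2=\frac{Q_2(x)}{|x|^2}+O(|x|^{-1}).
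$$
Here $Q_1,Q_2$ are $\mathbb R^{m-n}$-valued quadratic forms, and the expansions may be differentiated.

Let $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Put $\chi_1=\chi(\lambda^{-2/3}|x|)$, $\chi_2=1-\chi(\lambda^{-1/3}|x|)$, and
$$
v_1=\chi_1u_1,\qquad v_2=\chi_2\,\lambda u_2(x/\lambda).
$$
For small $\lambda>0$, the connected sum $G_\lambda(\Phi^1,\Phi^2)$ joins $\Phi^1$ to $\lambda\Phi^2$ by the graph of $v_1+v_2$ over $\{\lambda^{2/3}/2\le|x|\le4\lambda^{1/3}\}$.

**Lemma 4.2.** *As $\lambda\to0$, $\tilde E(G_\lambda)\to\tilde E(\Phi^1)+\tilde E(\Phi^2)$, uniformly over compact families of marked immersions. If neither immersion is a round sphere, the markings can be chosen so that*
$$\tilde E(G_\lambda)<\tilde E(\Phi^1)+\tilde E(\Phi^2)\qquad\text{for all small }\lambda.$$

*Proof.* Replacing $u_1$ by $v_1$ flattens $\Phi^1$ in a ball of radius $O(\lambda^{2/3})$, at cost $O(\lambda^{4/3})$. After an inversion, the same is true for $\Phi^2$.

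Let $\mathcal L(v)$ be the energy density of the graph of $v$. It equals $|D^{h+1}v|^2$ plus terms of order at least four in $v$. By locality,
$$
\tilde E(G_\lambda)-\tilde E(\Phi^1)-\tilde E(\Phi^2)=\int\big(\mathcal L(v_1+v_2)-\mathcal L(v_1)-\mathcal L(v_2)\big)\,dx+O(\lambda^{4/3}).
$$
On the annulus, $|x|^{l-1}|D^lv_1|\le C|x|$ and $|x|^{l-1}|D^lv_2|\le C\lambda/|x|$. So the nonquadratic terms contribute $O(\lambda^{5/3}|\log\lambda|)$. Replacing $u_1,u_2$ by their leading terms costs $O(\lambda^{4/3})$. With $U=Q_2/|x|^2$, the right side becomes
$$
2\lambda\int\big\langle D^{h+1}(\chi_1Q_1),D^{h+1}(\chi_2U)\big\rangle\,dx+O(\lambda^{4/3}). \tag{4.2}
$$
This is $O(\lambda|\log\lambda|)$, which proves the first assertion.

For the second, mark non-umbilic points, and choose the Möbius maps so that $Q_1,Q_2$ are trace-free and nonzero. Then
$$2U=Q_2(\partial)\big(|x|^2\log|x|\big),$$
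and $|x|^2\log|x|$ is a nonzero multiple of the fundamental solution of $\Delta^{h+1}$ on $\mathbb R^n$. Since $\Delta^{h+1}Q_1=0$, the integral in (4.2) equals
$$
(-1)^h\big\langle\Delta^{h+1}U,(1-\chi_1)Q_1\big\rangle=c_n\langle Q_1,Q_2\rangle,\qquad c_n\ne0.
$$

Now rotate the second marking by $R\in SO(n)\times SO(m-n)$. The function $R\mapsto\langle Q_1,RQ_2\rangle$ has mean zero. It is not identically zero. Indeed, the trace-free quadratic forms are an absolutely irreducible representation of $SO(n)$. So vanishing would make every coefficient of $Q_1$ orthogonal to every $SO(m-n)$-rotate of every coefficient of $Q_2$, which is impossible. Hence the function takes both signs, and we can make (4.2) negative. ∎

We record two consequences.

**(G1)** Let $\Phi^i\sim_{L_i}\Psi^i$ for $i=1,2$. For any markings and all sufficiently small $\lambda,\lambda'$, we have $G_\lambda(\Phi^1,\Phi^2)\sim_{L_1+L_2}G_{\lambda'}(\Psi^1,\Psi^2)$. To see this, carry the markings continuously along the two paths and use the uniformity in Lemma 4.2.

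**(G2)** An immersion with a flat neck is joined, at constant energy, to $G_\lambda(\Phi^+,\Phi^-)$ for small $\lambda$ and suitable markings. The path rotates $P$ to $\mathbb R^n$ and then shrinks the side adjacent to the inner boundary of the neck.

### 4.2. Compactness up to homotopies of small energy

**Lemma 4.3.** *For each $\Lambda\ge1$ there is $c_0>0$ with the following property. Let $E(\Phi_k)\le\Lambda$. After passing to a subsequence, and deforming $\Phi_k$ along paths that raise the energy by at most $o(1)$, one of the following holds.*

- **(a)** *The $\Phi_k$ converge smoothly after reparametrization.*
- **(b)** *Each $\Phi_k$ has a flat neck with $\tilde E(\Phi_k^\pm)\ge c_0$.*

*Proof.* Elements of Möb act through paths of constant energy. So we may place the images in $\mathbb R^m$. By Lemma 3.3 and Proposition 3.2, we may assume that
$$|\nabla^lA|\le C_l\rho_{Z_k}^{-l-1},$$
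where the $Z_k$ have a fixed number of entries.

*Normalization.* The transformation law of $A$ under inversion in the unit sphere, and Young's inequality, give
$$
\hat\nu\le C_*\big(\nu+|y|^{-n}\mu\big)\quad\text{on }\Sigma, \tag{4.3}
$$
where the hat denotes the inverted immersion. Put $\varepsilon'=\varepsilon/(2C_*)$. Translate and dilate so that a fixed closed unit ball has $\nu_k$-mass at least $\varepsilon'$, while every ball of smaller radius has mass less than $\varepsilon'$.

Along a subsequence, each entry of $Z_k$ either converges or satisfies $s_i+|z_i|\to\infty$. The immersions then converge locally smoothly outside a finite set. So some fixed ball misses the images for all large $k$. Take its center as the origin.

Let $\hat\Phi_k$ be the inverted immersions, composed with a reflection so that the map used lies in Möb. Their images are uniformly bounded. Along a subsequence, their measures $\hat\nu_k$ converge on $\mathbb R^m$ to a measure $\hat\nu$. By (4.3) and Lemma 2.1, every atom of $\hat\nu$ away from $0$ has mass at most $\varepsilon/2$.

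*First case: $\hat\nu(\{0\})<\varepsilon$.* Then a small constant is a scale function for all $\hat\Phi_k$ with $k$ large. Proposition 3.2 deforms them to immersions with bounded image, bounded volume, and uniform bounds on all $\nabla^lA$. This gives (a).

*Second case: $\hat\nu(\{0\})\ge\varepsilon$.* By (C) and (2.1), the measures $\nu_k+|y^\perp|^2|y|^{-n-2}\mu_k$ have bounded mass. Along a subsequence they converge locally to a finite measure. Choose $t_k\to\infty$ so slowly that, for every fixed $M$:

- the mass of these measures in $\{t_k/M\le|y|\le Mt_k\}$ tends to zero;
- $\rho_{Z_k}\ge|y|/2$ on that annulus for large $k$;
- the part of $\Sigma_k$ where $|y|\ge8t_k$ has $\hat\nu_k$-mass at least $\varepsilon/2$.

Then $\Phi_k/t_k$ subconverges smoothly on $\mathbb R^m\setminus\{0\}$ to a totally geodesic immersion with $y^\perp=0$. Each component of the limit covers a punctured $n$-plane through $0$. It does so once, because $n\ge3$. The number $\ell$ of components satisfies $1\le\ell\le C\Lambda$, by connectedness and Lemma 2.1.

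Cut off the graph functions of these sheets so that they vanish on $\{t_k\le|x|\le2t_k\}$. This is achieved along a path of cost $o(1)$, and it creates $\ell$ flat necks.

Cutting all these necks gives $\ell+1$ closed pieces, arranged as the vertices of a tree. One of the inner pieces has $\nu_k$-mass at least $\varepsilon'/(\ell+1)$. If it has a single neck, it is the closure of a one-ended immersion. If it has several necks, it has a double point at $\infty$. In both cases Lemma 4.1 gives $\tilde E\ge c_0(\Lambda)>0$.

The same argument, in the inverted picture, gives an outer piece with $\tilde E\ge c_0$. Choose a neck that separates these two pieces in the tree, and cut only there. By (4.1) and $\tilde E\ge0$, both sides have $\tilde E\ge c_0$. ∎

**Proposition 4.4.** *Suppose $\limsup\tilde E(\Phi_k)\le b$, and let $\sigma>0$. Then there is a smooth closed immersion $\Psi$ with $\tilde E(\Psi)\le b$ such that $\Phi_k\sim_{b+\sigma}\Psi$ along a subsequence.*

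*Proof.* Fix $\Lambda>\max(1,E(S^n)+b)$, take $c_0$ from Lemma 4.3, and argue by induction on $\lfloor b/c_0\rfloor$. In case (a), take $\Psi$ to be the limit. This is the only possible case when $b<2c_0$.

In case (b), we may assume that $\tilde E(\Phi_k^\pm)\to b^\pm\ge c_0$, with $b^++b^-\le b$. By induction, there are $\Psi^\pm$ such that, along a subsequ,
$$\tilde E(\Psi^\pm)\le b^\pm,\qquad\Phi_k^\pm\sim_{b^\pm+\sigma/3}\Psi^\pm.$$
By (G1) and (G2), $\Phi_k\sim_{b+\sigma}G_\lambda(\Psi^+,\Psi^-)$ for any fixed markings and any fixed small $\lambda$.

If neither $\Psi^\pm$ is round, Lemma 4.2 provides such a sum with $\tilde E<b$. If one of them is round, its $\tilde E$ is zero. Then $\tilde E(\Psi^+)+\tilde E(\Psi^-)\le b-c_0$, and the same conclusion holds. ∎

**Corollary 4.5.** *The energy attains its infimum on every path component of every sublevel set $\{E<\Lambda\}$ of immersions $\Sigma\to S^m$.*

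*Proof.* Apply Proposition 4.4 to a minimizing sequence, with $\sigma$ smaller than the difference between $\Lambda$ and the infimum. A reparametrization of $\Psi$ lies in the component. ∎

## 5. Filling estimates along paths of bounded energy

### 5.1. Coarse fillings

Let $\delta>0$ be a small constant, fixed in Section 5.2. The *Rips complex* of a metric space $X$ has as simplices the finite subsets of diameter at most $\delta$. The *area* of an edge loop is the least number of triangles in a filling. Define
$$
\operatorname{Fill}(X)=\sup\frac{\operatorname{Area}(\gamma)}{L(\gamma)^2},
$$
where $\gamma$ ranges over edge loops and $L(\gamma)$ is the number of edges.

We call a compact geodesic space *$(C_0,Q)$-controlled*, with $C_0\ge1$, if it is covered by $Q$ balls of radius $\delta/100$ and every edge loop with at most seven edges has area at most $C_0$. The following counting argument is in the spirit of [19].

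**Lemma 5.1.** *Let $(X_t)_{0\le t\le1}$ be a Gromov–Hausdorff continuous path of $(C_0,Q)$-controlled spaces. Then*
$$
1+\operatorname{Fill}(X_1)\le(5C_0)^{\exp(CQ^3)}\big(1+\operatorname{Fill}(X_0)\big).
$$

*Proof.* Suppose two such spaces $X,X'$ are at distance less than $\delta/4$. Choose maps $f:X\to X'$ and $f':X'\to X$ of distortion at most $\delta/2$, such that $f'f$ is within $\delta/2$ of the identity.

Apply $f$ to a loop with $L$ edges and insert midpoints. The result can be filled by $4L^2\operatorname{Fill}(X')$ triangles. Apply $f'$ and insert midpoints again. Each triangle becomes a loop with six edges. The boundary is joined to the original loop by $L$ loops with seven edges. Hence
$$
1+\operatorname{Fill}(X)\le5C_0\big(1+\operatorname{Fill}(X')\big). \tag{5.1}
$$

Now record the distances between the $Q$ centers, up to an error $\delta/100$. There are at most $\exp(CQ^3)$ possible records, and two spaces with the same record are at distance less than $\delta/4$.

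Sample the path so that consecutive spaces are that close. Whenever two samples have the same record, delete the samples between them. Apply (5.1) along the remaining chain. ∎

### 5.2. The pinched metric

Let $\Lambda$ be large. Let $Z_0$ be the configuration with centers $\Lambda^{-3}\mathbb Z^{m+1}\cap B_3$ and all radii $\Lambda^{-3}$. For a configuration $Z\supset Z_0$, put $\rho=\rho_Z$ and
$$
s_{ij}=s_i+s_j+|z_i-z_j|,\qquad\omega_Z(y)=\max_{i,j}\frac{s_{ij}}{(s_{ij}+|y-z_i|)^2}.
$$
For a closed immersion $\Phi$ into $B_2\subset\mathbb R^{m+1}$, let $X(\Phi,Z)$ be $\Sigma$ with the metric $\omega_Z(\Phi)^2g$. It depends continuously on $(\Phi,Z)$. Note that $\omega_{Z_0}\asymp\Lambda^3$ on $B_2$.

**Lemma 5.2.** *There are $\eta_1,\delta,C_0>0$, depending only on $n$ and $m$, with the following property. If $Z\supset Z_0$ has $N$ entries, $E(\Phi)\le\Lambda$ and $|A|\le\eta_1/\rho_Z$, then $X(\Phi,Z)$ is $(C_0,CN^2\Lambda)$-controlled.*

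*Proof.* Write $\omega=\omega_Z$, $\psi=\rho\,\omega$ and $X=X(\Phi,Z)$. Since $s_{ij}+|y-z_i|\ge\rho(y)$, we have $\psi\le1$ and $|D\log\omega|\le2/\rho$.

*Step 1: points where $\psi$ is not small.* Near any point $p$, the immersion is a graph of small slope over a ball of radius $\rho/4$, and $\omega$ varies there by a bounded factor. So there is $c_1>0$ such that the following holds for $s\le c_1\psi(p)$. The $X$-ball of radius $s$ about $p$ has volume at least $cs^n$. It lies in a disc that is $C$-bi-Lipschitz to a Euclidean ball of radius $s$.

*Step 2: points where $\psi$ is small.* Suppose $\psi(y_0)\le\tau$, where $y_0\in B_2$ and $\tau$ is small. Let the index $i$ realize $\rho_0=\rho(y_0)$, and take $z_i$ as the origin. For every $j$,
$$\psi(y_0)\ge\tfrac14\min\big(s_{ij}/\rho_0,\ \rho_0/s_{ij}\big).$$
So each $j$ is either *inner*, with $s_{ij}\le4\tau\rho_0$, or *outer*, with $s_{ij}\ge\rho_0/(4\tau)$. The index $i$ is inner, because $s_{ii}\le2\rho_0$. The entries of $Z_0$ are outer, because $\rho_0\le C\Lambda^{-3}$.

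Let $r$ be the largest $s_{ij}$ with $j$ inner, and $R$ the smallest $s_{ij}$ with $j$ outer. Then $|y_0|\asymp\rho_0$, and on $\{10r\le|y|\le R/10\}$ we have
$$
\rho\asymp|y|,\qquad\psi\asymp\frac r{|y|}+\frac{|y|}R. \tag{5.2}
$$
Indeed, a pair of inner indices contributes at most $Cr/|y|^2$ to $\omega$, and any other pair contributes at most $C/R$. The pairs defining $r$ and $R$ give the lower bound. The constants do not depend on $N$.

*Step 3: the sheets in this annulus.* By (5.2), $|y||A|\le C\eta_1$ there. Let $p$ be a point with $t=|\Phi(p)|\in[10^3r,10^{-3}R]$. Let $P$ be its affine tangent plane, and $y_P$ the point of $P$ nearest to the origin. If $|y_P|\ge t/10$, let $\Omega$ be the disc in $P$ of radius $10t$ about $y_P$. Otherwise, let $\Omega$ be the annulus in $P$ about $y_P$ with radii $t/10$ and $10t$.

Since $n\ge3$, $\Omega$ is simply connected. Moreover, loops of length $O(t)$ contract in it through loops of length $O(t)$. Along paths of such length the tangent plane turns by $O(\eta_1)$. So for small $\eta_1$, lifting paths shows that the immersion continues from $p$ as a single-valued graph over $\Omega$, which is small in $C^2$ after rescaling by $t$.

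This graph contains the component through $p$ of $\Phi^{-1}(\{t/4<|y|<4t\})$. We draw two conclusions.

1. The point $p$ is joined to a point with $|y|=2t$ by a path of $g$-length at most $Ct$, along which $t/2\le|y|\le2t$.
2. Every component of a regular level set of $|y|$ in this range is an $(n-1)$-sphere.

The Hessian of $|y|^2/2$ on $\Sigma$ is $g+y\cdot A$, which is positive definite here. So all critical points are nondegenerate minima. Let $a<b$ be regular values in $[10^3r,10^{-3}R]$. By Morse theory, each component $U$ of $\Phi^{-1}(\{a\le|y|\le b\})$ is either a disc with one minimum, or a product $S^{n-1}\times[a,b]$. In both cases $U$ is simply connected. Its intersection with a dyadic shell is connected, and therefore lies in a single one of the graphs above.

*Step 4: the covering number.* By Lemma 2.1 and a dyadic decomposition, each function in the definition of $\omega$ has $n$-th power of integral at most $C\Lambda$. So $X$ has volume at most $CN^2\Lambda$.

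Suppose $\psi(p)<\tau$. Repeating (1), we move outward from $p$ until $\psi\ge\tau$. By (5.2), the $X$-lengths of the steps form two geometric series, with sum at most $C\tau$.

Take $\tau=c\delta$. By Step 1, a maximal $\delta/200$-separated subset of $\{\psi\ge\tau\}$ has at most $CN^2\Lambda$ points. The $\delta/100$-balls about these points cover $X$.

*Step 5: short loops.* We claim that each ball $B^X(p,4\delta)$ lies in a simply connected set $U$ that is covered by $N_0=N_0(n,m)$ balls of radius $\delta/10$. If $\psi(p)\ge4\delta/c_1$, this follows from Step 1.

Otherwise, apply Step 2 at $\Phi(p)$. Fix a large constant $M$, and then take $\delta$ so small that $M\delta<10^{-4}$. Choose regular values $a\asymp r/(M\delta)$ and $b\asymp M\delta R$. Let $U$ be the component through $p$ from Step 3.

By (5.2), $2a\le|\Phi(p)|\le b/2$, and any path from $p$ to $\partial U$ has $X$-length at least $cM\delta>4\delta$. So $U$ contains the ball.

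Let $\theta$ be a small constant. By (1), each point of $U$ with $r/(\theta\delta)\le|y|\le\theta\delta R$ is within distance $C\theta\delta\le\delta/20$ of a point of $U$ with $|y|\ge\theta\delta R$. The rest of $U$ lies in $O(\log(M/\theta))$ dyadic shells. In each of them, $U$ lies in a single graph of $X$-size $O(M\delta)$. So this part is covered by a bounded number of balls of radius $\delta/20$. The claim follows.

Finally, consider an edge loop with at most seven edges. Join its vertices by geodesics. The resulting polygon is null-homotopic in some $U$ as in the claim. Divide each edge into ten parts, and move the vertices to nearby centers of the $N_0$ balls. This costs a bounded number of triangles.

By simplicial approximation of the homotopy, the new loop is null-homotopic in the Rips complex of the $N_0$ centers. There are only finitely many complexes with at most $N_0$ vertices, and finitely many loops with at most $70$ edges in each. So the area is bounded by a constant $C_0(n,m)$. ∎

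We now fix $\eta$ so small that the constant $C\eta$ in Proposition 3.2 is at most $\eta_1$.

### 5.3. The estimate along a path

**Proposition 5.3.** *Let $\Lambda\ge C$. Suppose $\Phi,\Phi':\Sigma\to S^m\subset\mathbb R^{m+1}$ satisfy $|\nabla^lA|\le\Lambda$ for $l\le k_0$, and are joined by a path along which $E<\Lambda$. Then*
$$
1+\operatorname{Fill}X(\Phi',Z_0)\le\exp\exp(\Lambda^C)\,\big(1+\operatorname{Fill}X(\Phi,Z_0)\big).
$$

*Proof.* For large $\Lambda$, $\rho_{Z_0}$ is a scale function for both endpoints, and it satisfies the hypothesis of Proposition 3.2(3).

By Lemma 3.3, the path splits into finitely many intervals, on each of which a fixed configuration with $N_1\le\Lambda^C$ entries gives a scale function. We form configurations consisting of $Z_0$ and two lists of $N_1$ entries.

On each interval, one list equals the configuration for that interval. At a junction we halt the immersion, and move the other list continuously to the configuration for the next interval. At both endpoints we move both lists onto entries of $Z_0$.

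This gives a continuous path of pairs $(\Phi_t,Z_t)$, with at most $\Lambda^C$ entries, such that $\rho_{Z_t}$ is always a scale function for $\Phi_t$. Replace each $\Phi_t$ by its time-one image under Proposition 3.2, applied in $\mathbb R^{m+1}$. At the two ends, attach the flow lines starting from $\Phi$ and $\Phi'$.

By Proposition 3.2, every pair on the new path satisfies the hypotheses of Lemma 5.2. Now apply Lemma 5.1. ∎

## 6. Proof of the main theorem

### 6.1. Immersions built from contractible complexes

For a finite simply connected simplicial complex $K$, let $a(K)$ be the largest filling area of a simple edge loop. Let $v(K)$ be its number of vertices. We measure distances in $K$ by barycentric coordinates. We use two known results.

**Novikov's theorem** ([23, §10]; see also [19]). There is a computable sequence of finite presentations of groups $G_j$, with $H_1(G_j)=H_2(G_j)=0$, such that no algorithm decides for which $j$ the group $G_j$ is trivial.

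By Hopf's theorem, all classes in $H_2$ of the presentation complex of $G_j$ are spherical. We can find a basis of such classes by a search, and attach $3$-cells along it. This gives a computable sequence of acyclic $3$-complexes, which are contractible exactly when $G_j$ is trivial. On the contractible ones, $a(K)$ is not eventually bounded by any computable function of $v(K)$. Otherwise a finite search would decide triviality.

**The examples of Lishak and Bridson** ([13], [5]; see also [14]). There are Andrews–Curtis trivial balanced presentations of the trivial group, with a bounded number of generators and total lengths $\ell_j\to\infty$, with the following property. The number of conjugates of relators needed to express some generator grows faster than every finite iterate of $\exp$ in $\ell_j$.

The triangulated presentation complexes are contractible $2$-complexes with $O(\ell_j)$ vertices. So $a(K)$ outgrows every finite iterate of $\exp$ in $v(K)$.

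Let $\mathcal K$ be the family of contractible complexes from the first construction if $n\ge6$, and from the second if $n=4$. In both cases $\dim K\le h$.

Fix $\Phi_0\in\mathcal R$ that misses $\infty$ and contains a flat disc in $\mathbb R^n\subset\mathbb R^{n+1}\subset\mathbb R^m$. From now on, constants may also depend on $\Phi_0$.

**Lemma 6.1.** *Let $K\in\mathcal K$ and $B=\exp(v(K)^C)$. There is $\Phi_K\in\mathcal R$ such that:*

1. *$E(\Phi_K)\le B$ and $|\nabla^lA|\le B$ for $l\le k_0$;*
2. *there is a $B$-Lipschitz map $f:(\Sigma,g_{\Phi_K})\to K$ such that every simple edge loop of $K$ is within distance $1/(10n)$ of $f\circ\gamma$, for some loop $\gamma$ of length at most $B$.*

*Proof.* We call a quantity *controlled* if it is at most $\exp(v(K)^C)$.

Place the vertices of $K$ at the points $(i,i^2,\dots,i^{n+1})$. This embeds $K$ linearly in $\mathbb R^{n+1}$. Cut a large cube by the hyperplanes that define the simplices of $K$, and subdivide barycentrically twice. This gives a triangulation in which $K$ is a full subcomplex. Its vertices have rational coordinates of controlled height.

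Let $u$ be the piecewise linear function equal to $0$ at the vertices in $K$ and to $1$ at the others. A point with $0<u<1$ has a unique expression
$$x=(1-u)\,\pi_0(x)+u\,\pi_1(x),\qquad\pi_0(x)\in K,\quad u(\pi_1(x))=1.$$
The retraction $\pi_0$ has a controlled Lipschitz constant on $\{u\le3/4\}$. So does the vector field $\xi=\pi_1-\pi_0$ on $\{1/4\le u\le3/4\}$, and $\partial_\xi u=1$.

Let $u_\tau$ be the mollification of $u$ at a scale $\tau$, with $1/\tau$ controlled but large. Then $|u_\tau-u|\le1/10$, and $\partial_\xi u_\tau\ge1/2$ on $\{1/3\le u\le2/3\}$. Hence $\mathcal N=\{u_\tau\le1/2\}$ is a smooth regular neighborhood of $K$. Its boundary meets each segment from $\pi_0(x)$ to $\pi_1(x)$ exactly once. The volume of $\partial\mathcal N$ and its curvature derivatives up to order $k_0$ are controlled.

The domain $\mathcal N$ is a smooth ball. It is contractible, and its boundary is simply connected because $K$ has codimension at least three. For $n\ge6$ the h-cobordism theorem applies. For $n=4$, the Andrews–Curtis moves are realized by handle slides [1].

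Given a simple edge loop, translate it by a small vector so that its distance from $K$ has a controlled reciprocal. This is possible because the vectors for which the translate meets $K$ form a controlled number of polytopes of dimension at most $h+1<n+1$. Push the translate along the segments to $\partial\mathcal N$. We obtain a loop $\gamma$ of controlled length, with $\pi_0\circ\gamma$ close to the given loop.

Finally, place a small copy of $\partial\mathcal N$ above the flat disc of $\Phi_0$. Join its lowest point to the disc by a tube of controlled geometry. Since $\mathcal N$ is a ball, the resulting immersion $\Phi_K$ is regularly homotopic to $\Phi_0$.

Let $f$ be $\pi_0$, modified slightly so that it is constant near the tube, and extended by that constant to the rest of $\Sigma$. Divert the loops $\gamma$ around the tube. ∎

### 6.2. Proof of Theorem 1.2

Let $K\in\mathcal K$, and let $\Lambda\ge B$ be large. Suppose that $\Phi_K$ is joined to a reparametrization of $\Phi_0$ by a path along which $E<\Lambda$. We claim that
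$$
a(K)\le\exp\exp(\Lambda^C). \tag{6.1}
$$

The metric of $X(\Phi_0,Z_0)$ is comparable to $\Lambda^6g_{\Phi_0}$. Using geodesics to a base point, an edge loop with $L$ edges splits into $L$ loops of bounded $g_{\Phi_0}$-length. Since $\Sigma$ is compact and simply connected, each of these bounds a disc with bounded Lipschitz constant. Therefore $\operatorname{Fill}X(\Phi_0,Z_0)\le C\Lambda^6$. Proposition 5.3 then gives
$$\operatorname{Fill}X(\Phi_K,Z_0)\le\exp\exp(\Lambda^C).$$

Take a simple edge loop of $K$, and the loop $\gamma$ from Lemma 6.1. Subdivide $\gamma$ into $L\le CB\Lambda^3$ edges of the Rips complex, and fill it there. The map $f$ sends each triangle of the filling to a set of diameter at most $CB\Lambda^{-3}$, which is small.

Send each vertex $x$ of the filling to a vertex of $K$ at which $f(x)$ has its largest barycentric coordinate. This produces a simplicial disc in $K$. Its boundary is joined to the given loop by $O(L)$ triangles. This proves (6.1).

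Now put $\Lambda_K=F(B)$. It is bounded by a computable function of $v(K)$ if $n\ge6$, and by a finite iterate of $\exp$ if $n=4$. By Section 6.1, there are $K_j\in\mathcal K$ with $v(K_j)\to\infty$ for which (6.1) fails at $\Lambda=\Lambda_{K_j}$.

Let $\mathcal C_j$ be the path component of $\{E<\Lambda_{K_j}\}$ that contains $\Phi_{K_j}$. By the claim, it contains no reparametrization of $\Phi_0$. By Corollary 4.5, $E$ has a minimizer $\Psi_j$ on $\mathcal C_j$.

We have $E(\Psi_j)\le E(\Phi_{K_j})$, so $F(E(\Psi_j))\le\Lambda_{K_j}$. A path from $\Psi_j$ to an immersion of smaller energy must leave $\mathcal C_j$. This proves (2).

The set $\mathcal C_j$ is open, so $\Psi_j$ is a local minimizer, and hence a critical point. By Lan's theorem [11, Thm. 1.2], critical immersions of (1.1) are real-analytic in harmonic coordinates. This proves (3).

Suppose (1) fails, so that $\tilde E(\Psi_j)\le b$ along a subsequence. By Proposition 4.4, along a further subsequence, all $\Psi_j$ satisfy $\Psi_j\sim_{b+1}\Psi$ for one fixed $\Psi$. The first of them lies in $\mathcal R$, so it is joined to $\Phi_0$ below some finite level. Hence all of them are joined to reparametrizations of $\Phi_0$ below one fixed level. This contradicts the choice of $\mathcal C_j$, because $\Lambda_{K_j}\to\infty$. ∎

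*Proof of Corollary 1.3.* Let $\Phi_0$ be a round sphere. Let $\Phi_K$ parametrize the unknotted hypersphere $\partial\mathcal N$ itself, with $f=\pi_0$. The conclusions of Lemma 6.1 hold for this immersion, so (6.1) applies. All round spheres are equivalent under Möb, up to reparametrization. Hence $\mathcal C_j$ contains no round sphere, and $S=\Phi_{K_j}(S^n)$ has the required property. ∎
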